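\documentclass[reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\loc}{\mathrm{loc}}

\title[Stochastic wave maps with space-time white noise]{A moving-frame approach to the stochastic wave maps equation with space-time white noise}
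\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study wave maps from $\R^{1+1}$ into an arbitrary closed Riemannian manifold, forced by space-time white noise. Brze\'zniak and Ondrej\'at constructed global solutions when the noise is regular in space. We prove that these solutions converge as the noise becomes white, globally in time and without renormalization. The limit does not depend on the mollifier and is covariant under rotations of the noise. The main ingredient is a coordinate-free analysis of the noise in frames that are parallel along light rays.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a closed Riemannian manifold, isometrically embedded in $\R^n$. A wave map $\phi\colon\R^{1+1}\to M$ is a solution of $\nabla_t\partial_t\phi=\nabla_x\partial_x\phi$. It describes an elastic string moving in $M$, and it is a classical field of the nonlinear sigma model. In terms of the null derivatives $\partial_\pm=\partial_t\pm\partial_x$, the equation reads $\nabla_\mp\partial_\pm\phi=0$. Thus each null derivative is parallel along the light rays of the opposite family. Its length is therefore conserved, which is why regular solutions are global \cite{Gu80,KT98}.

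Coupling the string to a heat bath leads to the stochastic wave maps equation
\begin{equation}\tag{SWM}\label{eq:SWM}
\nabla_t\partial_t\phi-\nabla_x\partial_x\phi+2\gamma\,\partial_t\phi=\beta(\phi)+\sigma(\phi)\xi,\qquad (\phi,\partial_t\phi)(0)=(\phi_0,\phi_1).
\end{equation}
Here $\xi$ is an $\R^m$-valued space-time white noise on $[0,\infty)\times\R$, $\gamma\in\R$, $\beta$ is a smooth vector field, and the linear maps $\sigma(q)\colon\R^m\to T_qM$ depend smoothly on $q\in M$. We call the noise \emph{isotropic} if $\sigma\sigma^T$ is the orthogonal projection $\sP$ onto $TM$. For isotropic noise, $\gamma>0$, and a gradient field $\beta$, \eqref{eq:SWM} is the Langevin equation of the string. It is the hyperbolic counterpart of the geometric stochastic heat equation of \cite{BGHZ22}. The analysis of \eqref{eq:SWM} faces two obstacles:
\[
\textup{(I) a singular nonlinearity}\qquad\text{and}\qquad\textup{(II) infinite energy.}
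\]
As for (I), the nonlinearity is $\II(\phi)(\partial_+\phi,\partial_-\phi)$, where $\II$ is the second fundamental form. Both of its arguments are as rough as spatial white noise, and $\phi$ has H\"older regularity just below $\frac12$. The deterministic theory in H\"older spaces requires regularity above $\frac12$ \cite[Theorem 1.2]{BLS24}, and the equation has no nonlinear smoothing. As for (II), the noise instantly makes both the energy and the lengths $|\partial_\pm\phi|$ infinite, so the usual routes to global existence are closed.

The Cauchy problem for \eqref{eq:SWM} has been studied extensively for more regular forcing. Brze\'zniak and Ondrej\'at \cite{BO07} constructed unique global solutions when the noise is white in time and has a spatial derivative; see \cite{BO13} for weak solutions in higher dimensions. Brze\'zniak and Rana \cite{BR20} obtained local solutions for fractional Brownian sheets with Hurst indices above $\frac34$, whereas white noise has index $\frac12$. Deterministic forcing is treated in \cite{BJR24}. The unforced equation with Brownian data is the subject of \cite{BLS24,BJ22,B23}, and an Abelian gauge-covariant wave equation with white noise was solved in \cite{BRo23}. There is also an exact two-parameter stochastic calculus for characteristic initial value problems, due to Norris \cite{N95}, which we discuss in Remark \ref{rem:norris}. To our knowledge, it was open whether the solutions of \eqref{eq:SWM} have a limit as the noise becomes white, even for short times and even when $M$ is a sphere.

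In this article we show that they do, for all times and all closed targets. Our starting point is the work of Bringmann and Cao \cite{BC23} on the stochastic Yang-Mills heat equation, from which we take two ideas. The first is to analyze tensor products of stochastic objects before any nonlinearity is applied, so that all resonances appear as contractions of a single tensor. The second is to rotate the spatially mollified noise by an adapted orthogonal transformation, and to exploit that the result is still an It\^o integral in time. Rotations of the noise already play a central role in \cite{CCHS22}.

\subsection{Main results}

Let $\rho\in C_c^\infty([-1,1])$ have integral one, let $\rho_\ep=\ep^{-1}\rho(\cdot/\ep)$, and let $\xi^\ep$ be the convolution of $\xi$ with $\rho_\ep$ in the spatial variable. We consider
\begin{equation}\tag{$\mathrm{SWM}_\ep$}\label{eq:SWMe}
\nabla_t\partial_t\phi^\ep-\nabla_x\partial_x\phi^\ep+2\gamma\,\partial_t\phi^\ep=\beta(\phi^\ep)+\sigma(\phi^\ep)\xi^\ep,\qquad(\phi^\ep,\partial_t\phi^\ep)(0)=(\phi_0,\phi_1).
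\end{equation}
The initial data are deterministic and lie in $H^2_\loc\times H^1_\loc$, with $\phi_0(x)\in M$ and $\phi_1(x)\in T_{\phi_0(x)}M$. Then \eqref{eq:SWMe} has a unique global solution (Proposition \ref{prop:regular}). By the $C_x^{\alpha-1}$-norm of a distribution we mean the $C_x^\alpha$-norm of its primitive that vanishes at $x=0$.

\begin{theorem}[Global well-posedness]\label{thm:main}
There is a continuous adapted random field $\phi\colon[0,\infty)\times\R\to M$, which does not depend on $\rho$, with the following property. For every $\alpha\in(0,\frac12)$ there is $\theta>0$ such that, for all $p\geq1$ and all rectangles $\mathcal D=[0,T]\times[-R,R]$,
\[
\E\Big[\|\phi^\ep-\phi\|_{C^\alpha(\mathcal D)}^p+\|\partial_t\phi^\ep-\partial_t\phi\|_{C^0_tC_x^{\alpha-1}(\mathcal D)}^p\Big]^{1/p}\leq C\ep^\theta
\]
for all small $\ep$. In particular, the convergence is almost sure along dyadic $\ep$. Moreover, $\phi$ is the first component of the unique solution of the It\^o system in Definition \ref{def:system}.
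\end{theorem}

We now describe the proof. Let $E_\pm$ be the parallel transports along the two families of light rays. Integrating the equation along these rays gives the exact representation
\begin{equation}\label{eq:intro-ansatz}
\partial_\mp\phi^\ep=e^{-\gamma t}E_\pm(N_\pm+\Lambda_\pm),
\end{equation}
where $N_\pm$ is a stochastic integral of the rotated noise and $\Lambda_\pm$ is of lower order. Since the frames are orthogonal, $N_\pm$ obeys the same moment bounds as in the linear theory, for all times. The difficulty lies in the product $E_\pm N_\pm$. Following \cite{BC23}, we treat it in two steps.
\begin{enumerate}[label=(\roman*)]
\item We compute the resonant part of the tensor product $N_\pm\otimes N_\pm$ at nearby points. It is given by a bounded symmetric tensor $Q_\pm$.
\item We insert this tensor into the derivative of $E_\pm$ across the ray, which is an integral of the curvature of $M$. For isotropic noise, the contraction produces the Ricci tensor. It plays the role that the Killing map plays in \cite{BC23}.
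\end{enumerate}
In contrast to the parabolic setting, the resonance is finite but nonlocal. The drift along a ray of one family is itself a singular integral along the rays of the other family. We close this loop by a Gronwall argument that loses only a factor $\ep^{-o(1)}$ on every bounded time interval (Proposition \ref{prop:apriori}). This replaces the missing conservation law. The sizes of the main objects are listed in Figure \ref{fig:sizes}.

\begin{figure}
\centering
\begin{tabular}{|c|c|c|c|c|c|c|}
\hline
Object & $E_\pm$ & $Q_\pm$ & $\Lambda_\pm$ & $N_\pm$ & $\partial_\pm\phi^\ep$ & $\partial_\mp E_\pm$\\ \hline
Size & $1$ & $1$ & $1$ & $\ep^{-1/2}$ & $\ep^{-1/2}$ & $\ep^{-1/2}$\\ \hline
\end{tabular}
\caption{Sizes of the main objects, up to factors $\ep^{-o(1)}$.}\label{fig:sizes}
\end{figure}

Our second result concerns the coefficient $\sigma$. Replacing $\sigma$ by $\sigma U$, with $U\colon M\to O(m)$, is a change of gauge for the noise. It changes the law of $\phi^\ep$ in general, because mollification does not commute with multiplication by $U(\phi^\ep)$. The symmetry is restored in the limit. We write $\Phi(\sigma,\xi)$ for the limit in Theorem \ref{thm:main}.

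\begin{theorem}[Gauge-covariance]\label{thm:gauge}
Let $\sigma$ and $\bar\sigma$ be smooth, with $\bar\sigma=\sigma U$ for a Borel map $U\colon M\to O(m)$. Let $\bar\phi=\Phi(\bar\sigma,\xi)$. Then $U(\bar\phi)\xi$ is a space-time white noise, and almost surely
\[
\Phi(\bar\sigma,\xi)=\Phi\big(\sigma,U(\bar\phi)\xi\big).
\]
Consequently, the law of the limit depends on $\sigma$ only through $\sigma\sigma^T$. For isotropic noise, it is determined by the Riemannian metric, $\beta$, $\gamma$, and the initial data.
\end{theorem}

\begin{remark}[Comparison with \cite{N95}]\label{rem:norris}
The closest earlier work is that of Norris \cite{N95}, which was preceded by the scalar theory of Hajek \cite{H82}. Norris interprets hyperbolic equations with data on two characteristic axes directly as identities between two-parameter semimartingales. He proves existence and uniqueness in this sense and constructs Brownian sheets in manifolds. The use of transports along both coordinate families is due to him, and our It\^o system is a version of his equations for the Cauchy problem. A Ricci drift of the same origin appears in Driver's flow on path space \cite{D92}.

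The main new assertion of Theorem \ref{thm:main} is the convergence of the solutions of the wave equation \eqref{eq:SWMe}, that is, a global theorem of Wong-Zakai type \cite{WZ65}. The exact calculus does not apply to these solutions, which are $C^1$ and have no martingale part along any ray.
\end{remark}

\subsection{Open problems}

\subsubsection{Periodic strings and long times}
Our argument uses that two light rays meet at most once. This fails on the circle for large times, and we do not treat that case. We also do not study the behavior of \eqref{eq:SWM} as $t\to\infty$.

\subsubsection{The overdamped limit}
After rescaling time, the limit $\gamma\to\infty$ should lead to a geometric stochastic heat equation. Our estimates are not uniform in this regime.

\subsection{Overview of the article}
Section \ref{sec:prelim} fixes notation. In Section \ref{sec:ansatz} we derive \eqref{eq:intro-ansatz} and state the It\^o system. Section \ref{sec:integrals} contains four lemmas on stochastic integrals. The core of the article is Section \ref{sec:objects}, where we show that $\phi^\ep$ solves the It\^o system up to a small error. In Section \ref{sec:nonlinear} we prove that this system is stable and deduce Theorem \ref{thm:main}. Theorem \ref{thm:gauge} is proved in Section \ref{sec:gauge}.

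\section{Preliminaries}\label{sec:prelim}

\subsection{Parameters}
Throughout, $0<\ep\leq\frac1{20}$, and $T\geq1$ is an arbitrary time horizon. Constants may depend on $T$, $M$, $\beta$, $\gamma$, $\sigma$, $\rho$, and the initial data. They do not depend on $\ep$ or on the spatial position. We write $\|\cdot\|_p$ for the $L^p$-norm on the probability space, with $p\geq2$. The following notation is modeled on \cite{EKY13}.

\begin{definition}
Let $f$ be a random variable that depends on $\ep$ and on further parameters, such as a point of $[-\frac12,T]\times\R$. For a deterministic $a>0$, we write $f\prec a$ or $f=O_\prec(a)$ if
\[
\|f\|_p\leq C_{p,\kappa}\,\ep^{-\kappa}a\qquad\text{for all }p<\infty\text{ and }\kappa>0,
\]
uniformly in the parameters. An event holds \emph{with overwhelming probability} if its complement has probability $O(\ep^D)$ for every $D$.
\end{definition}

Bounds of the form $f\prec a$ can be multiplied and integrated, and they are preserved by conditional expectations. If $f\prec a$, then $|f|\leq\ep^{-\kappa}a$ with overwhelming probability, for every $\kappa>0$.

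\subsection{Explicit geometric formulas}
For $q\in M$ and $w\in T_qM$, let $A(q)[w]=[D\sP(q)w,\sP(q)]\in\mathfrak{so}(n)$. We extend $A$ to a smooth compactly supported $\mathfrak{so}(n)$-valued one-form on $\R^n$. For tangent vectors, $A[w]w'=\II(w,w')$. The connection $\nabla=d-A$ on $M\times\R^n$ preserves $TM$ and restricts there to the Levi-Civita connection. We denote its curvature by $\Rc[u,v]=[\nabla_u,\nabla_v]$. For a bilinear map $B$ on $\R^n$ and a matrix $Q$, we write
\[
B:Q=\sum_{i,j}Q^{ij}B(e_i,e_j).
\]
This contraction does not depend on the orthonormal basis $(e_i)$.

\subsection{Light rays and filtrations}
A \emph{$\pm$-ray} is an integral line of $\partial_\pm$, parametrized by time. The $\pm$-ray through $z=(t,x)$ is $z^\pm(s)=(s,x\mp(t-s))$. We define
\[
\tau_\pm^rf(z)=f(z^\pm(t-r)),\qquad I_\pm f(z)=\int_0^tf(z^\pm(s))\,ds.
\]
Segments of rays are measured by $dt$, and horizontal segments by $dx$. The backward light cone of $z$ is $\triangle(z)=\{(t',x'):t'\geq0,\ |x'-x|\leq t-t'\}$. The reflection $x\mapsto-x$ exchanges the two signs, and we often state only one of two mirror statements.

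Let $(\mathcal F_t)$ be the time filtration of $\xi$. Unless stated otherwise, stochastic integrals are It\^o-Walsh integrals for this filtration \cite{W86}. Let $\Gc^\pm_r$ be the completed $\sigma$-field generated by the noise in $\{t\pm x\leq r\}$.

\begin{definition}
A measurable random field $f$ is \emph{causal} if $f(z)$ is determined by the noise in $\triangle(z)$. It is \emph{$\ep$-causal} if $f(t,x)$ is determined by the noise in $\{0\leq t'\leq t,\ |x'-x|\leq t-t'+\ep\}$.
\end{definition}

If $f$ is $\ep$-causal, then $f(t,x)$ is $\Gc^\pm_{t\pm x+\ep}$-measurable and $\tau_\pm^\ep f(t,x)$ is $\Gc^\pm_{t\pm x-\ep}$-measurable. Moreover, the field $f(t-\ep,x)$ is causal.

\subsection{The regularized equation}

\begin{proposition}[\cite{BO07}]\label{prop:regular}
Equation \eqref{eq:SWMe} has a unique global adapted $M$-valued solution with paths in $C^0_tH^2_\loc\cap C^1_tH^1_\loc$. Its restriction to $\triangle(z)$ is determined by the data on the base of $\triangle(z)$ and by $\xi^\ep$ in $\triangle(z)$.
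\end{proposition}

In \cite{BO07} this is stated for one noise and without lower-order terms, and the proof is the same in our setting. Local existence, uniqueness, and finite speed of propagation hold for any semilinear wave equation with smooth coefficients. The constraint $\phi^\ep\in M$ follows from uniqueness, once the coefficients are extended equivariantly under the reflection across $M$. Blowup is excluded by It\^o's formula for the $L^2$-norms of $w=(\partial_+\phi^\ep,\partial_-\phi^\ep)$ and $\nabla_xw$ on truncated cones. The only superlinear term comes from the curvature, and it is bounded by $C\|w\|_{L^6}^3\|\nabla_xw\|_{L^2}\leq C\|w\|_{L^2}^2(\|w\|_{L^2}+\|\nabla_xw\|_{L^2})^2$.

By finite speed of propagation, we may and do assume that $\partial_x\phi_0$ and $\phi_1$ have compact support. They are then bounded and $\frac12$-H\"older. We also set $\xi=0$ for $t<0$ and extend $\phi^\ep$ to $-1\leq t\leq0$ by solving the unforced equation backward. For negative times, all fields below are then deterministic, bounded, and independent of $\ep$.

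\section{Moving-frame Ansatz}\label{sec:ansatz}

From here until the end of Section \ref{sec:objects}, we omit the superscript $\ep$ from $\phi^\ep$ and from the fields derived from it. The null derivatives $w_\pm=\partial_\pm\phi$ are continuous, and \eqref{eq:SWMe} takes the form
\begin{equation}\label{eq:null}
\partial_\pm w_\mp=A(\phi)[w_\pm]w_\mp-\gamma(w_++w_-)+\beta(\phi)+\sigma(\phi)\xi^\ep.
\end{equation}
By the mild formulation, \eqref{eq:null} holds as an It\^o equation along every $\pm$-ray. We define the frames $E_\pm\in SO(n)$, their damped versions $O_\pm$, and the rotated noise coefficients $S_\pm$ by
\begin{equation}\label{eq:frames}
\partial_\pm E_\pm=A(\phi)[w_\pm]E_\pm,\quad E_\pm(0,x)=\Id,\qquad O_\pm=e^{-\gamma t}E_\pm,\qquad S_\pm=O_\pm^{-1}\sigma(\phi).
\end{equation}
The subscript of each new object indicates the ray along which it is integrated. We set
\begin{align}
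N_\pm(z)&=\int_0^t\!\int_\R S_\pm(z^\pm(s))\,\rho_\ep\big(x\mp(t-s)-y\big)\,\xi(ds,dy),\label{eq:N}\\
\Lambda_\pm(z)&=w_\mp(z^\pm(0))+I_\pm\big(O_\pm^{-1}(\beta(\phi)-\gamma w_\pm)\big)(z).\label{eq:Lambda}
\end{align}
Since $O_\pm$ is $C^1$ along $\pm$-rays, the product rule and \eqref{eq:null} give our Ansatz
\begin{equation}\label{eq:ansatz}
w_\mp=O_\pm(N_\pm+\Lambda_\pm).
\end{equation}
In particular, $N_\pm$ has a continuous version.

We also need the derivative of $E_\pm$ across its ray. Commuting $\nabla_+$ and $\nabla_-$ yields
\begin{equation}\label{eq:Omega}
\begin{aligned}
\partial_\mp E_\pm&=A(\phi)[w_\mp]E_\pm+E_\pm\Omega_\pm,\\
\Omega_\pm(z)&=\Omega_\pm(z^\pm(0))+I_\pm\big(E_\pm^T\Rc(\phi)[w_\pm,w_\mp]E_\pm\big)(z),
\end{aligned}
\end{equation}
where $\Omega_\pm(0,\cdot)=\pm2A(\phi_0)[\partial_x\phi_0]$ is bounded. These identities contain only first derivatives of $\phi$, so they extend from smooth maps to $C^1$-maps by approximation. Finally, we introduce
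\begin{equation}\label{eq:QL}
\begin{gathered}
\Theta_\pm(u,v)=E_\pm^T\Rc(\phi)[w_\pm,O_\pm u]E_\pm v,\\
Q_\pm=I_\pm\big(1_{t\geq0}S_\pm S_\pm^T\big),\qquad L_\pm=I_\pm(\Theta_\pm:Q_\pm).
\end{gathered}
\end{equation}
By \eqref{eq:ansatz}, the integrand in \eqref{eq:Omega} equals $\Theta_\pm(N_\pm+\Lambda_\pm,\cdot\,)$. All fields defined so far are $\ep$-causal.

We collect the quantities that converge as $\ep\to0$ into
\[
X_\pm=(\phi,E_\pm,Q_\pm),\qquad K_\pm=\Lambda_\pm+\tfrac14L_\pm,\qquad Y_\pm=(X_\pm,K_\pm).
\]
For $t\leq T$, the field $X_\pm$ takes values in a fixed compact set. For $t\geq0$, we have the ordinary differential equation
\begin{equation}\label{eq:ODE}
\partial_\pm Y_\pm=\sF(t,X_\pm)w_\pm+\sG(t,X_\pm).
\end{equation}
With $X=(\phi,E,Q)$, $O=e^{-\gamma t}E$, and $S=O^{-1}\sigma(\phi)$, its smooth coefficients are
\begin{align*}
\sF(t,X)w&=\Big(w,\ A(\phi)[w]E,\ 0,\ -\gamma O^{-1}w+\tfrac14\textstyle\sum_{i,j}Q^{ij}E^T\Rc(\phi)[w,Oe_i]Ee_j\Big),\\
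\sG(t,X)&=\big(0,\ 0,\ SS^T,\ O^{-1}\beta(\phi)\big).
\end{align*}
The initial value at the foot of the ray is $Y_\pm^0(z)=(\phi_0,\Id,0,\phi_1\mp\partial_x\phi_0)(x\mp t)$.

To state the limiting equation, let $f(t,X)$ be a smooth matrix-valued function with $n$ columns. We put $f'[w]=D_\phi f\,w+D_Ef\,(A(\phi)[w]E)$ and
\begin{equation}\label{eq:B}
B_f(t,X_\pm,X_\mp)(u,v)=\big(f'[O_\mp u]+fA(\phi)[O_\mp u]\big)O_\mp v,
\end{equation}
where $f$ and $f'$ are evaluated at $(t,X_\pm)$. We then define
\[
\sH(t,X_\pm,X_\mp)=\sG(t,X_\pm)+\tfrac14B_\sF(t,X_\pm,X_\mp):Q_\mp.
\]
For bounded causal fields $S$ and $g$, with $g$ continuous, let
\begin{equation}\label{eq:J}
\Mc[S](z)=\frac12\int_{\triangle(z)}S\,d\xi,\qquad J_\pm(g,S)(z)=\int_0^tg(z^\pm(s))\,d\Mc[S](z^\pm(s)).
\end{equation}
The second expression is a one-parameter It\^o integral, since $\Mc[S]$ is a martingale along every ray (Lemma \ref{lem:cone}). We suppress the argument $t$ of the coefficients from now on.

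\begin{definition}[It\^o system]\label{def:system}
Let $\Uc$ be a causal $O(m)$-valued field. It equals $\Id$ except in Section \ref{sec:gauge}. A solution of the It\^o system is a pair of measurable fields $Y_\pm=(X_\pm,K_\pm)$, with $X_\pm=(\phi,E_\pm,Q_\pm)$, that satisfies the following conditions.
\begin{enumerate}[label=(\roman*)]
\item The fields $X_\pm$ are continuous and causal, with $\phi\in M$ and $E_\pm\in SO(n)$.
\item On each strip $[0,T]\times\R$, the fields $Q_\pm$ are bounded, and so is $\|K_\pm\|_p$ for every $p$.
\item At every point, almost surely,
\begin{equation}\label{eq:system}
Y_\pm=Y_\pm^0+J_\pm\big(\sF(X_\pm)O_\mp,S_\mp\Uc\big)+I_\pm\big(\sF(X_\pm)O_\mp K_\mp+\sH(X_\pm,X_\mp)\big).
\end{equation}
\end{enumerate}
\end{definition}

\begin{remark}
The first component of \eqref{eq:system} says that the covariant It\^o differential of $\phi$ along a $\pm$-ray is $O_\mp(d\Mc[S_\mp]+K_\mp\,dt)$. If the noise is isotropic and $\gamma=0$, then $Q_\pm$ is $t$ times the projection $\sP$ at the foot of the ray, and
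\[
L_\pm=I_\pm\big(t\,E_\pm^T\,\mathrm{Ric}(w_\pm)\big).
\]
The limit $\phi$ then has quadratic variation $\frac t2\sP(\phi)\,dt$ along every ray. Hence the restriction $\alpha<\frac12$ in Theorem \ref{thm:main} cannot be removed.
\end{remark}

\section{Stochastic integrals along light rays}\label{sec:integrals}

The integral $N_-$ is an It\^o integral in time. We also need it to be centered when we condition on a null half-plane.

\begin{lemma}\label{lem:enlarge}
Let $D\subset[0,\infty)\times\R$ be a Borel set, and let $H$ be a square-integrable predictable field that vanishes on $D$. Then $\int_0^t\int_\R H\,d\xi$ is a martingale for the filtration $\mathcal F_t\vee\sigma(\xi|_D)$, with its usual bracket. In particular, the It\^o isometry holds conditionally on $\xi|_D$.
\end{lemma}

\begin{proof}
The integral involves only $\xi|_{D^c}$. The restriction of $\xi|_{D^c}$ to times after $t$ is independent of $\mathcal F_t\vee\sigma(\xi|_D)$.
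\end{proof}

We call an $\ep$-causal field $\zeta$ a \emph{$\pm$-innovation} if $\E[\zeta(t,x)\mid\Gc^\pm_{t\pm x-\ep}]=0$. The integrand of $N_-(t,x)$ vanishes on $\{t'+x'\leq t+x-\ep\}$. Thus $N_-$ and $(1-\tau_-^r)N_-$ are $+$-innovations. Since $S_-$ is bounded and $\|\rho_\ep\|_{L^2}^2\leq C\ep^{-1}$, the Burkholder-Davis-Gundy inequality and Lemma \ref{lem:enlarge} give
\begin{equation}\label{eq:N-bounds}
\begin{gathered}
\|N_-\|_p\leq C\sqrt p\,\ep^{-1/2},\qquad(1-\tau_-^r)N_-\prec(r/\ep)^{1/2},\\
\E\big[|N_-(t,x)|\ \big|\ \Gc^+_{t+x-\ep}\big]\leq C\ep^{-1/2}.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:lag}
Let $(\Gc_s)$ be a filtration and let $h>0$. Suppose that $y_s$ is $\Gc_{s+h}$-measurable and that $\E[y_s\mid\Gc_s]=0$. Then, for every interval $\Sigma$,
\[
\Big\|\int_\Sigma y_s\,ds\Big\|_p\leq C_p(h|\Sigma|)^{1/2}\sup_s\|y_s\|_p.
\]
\end{lemma}

\begin{proof}
If $|\Sigma|\leq h$, use Minkowski's inequality. Otherwise, write the integral as $\int_0^h\sum_k(1_\Sigma y)_{r+kh}\,dr$. For each $r$, the sum has at most $2|\Sigma|/h$ nonzero terms, and these are martingale differences. Now apply Burkholder's inequality.
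\end{proof}

\begin{lemma}\label{lem:innovation}
Let $\zeta$ be a $+$-innovation with $\zeta\prec b$. Let $f$ be $\ep$-causal, with $f\prec a$ and $(1-\tau_+^\ep)f\prec\ep^{1/2}a$. If $\Sigma$ is a segment of a $+$-ray or a horizontal segment, of bounded length, then
\[
\int_\Sigma f\zeta\prec(\ep|\Sigma|)^{1/2}ab.
\]
\end{lemma}

\begin{proof}
The field $(\tau_+^\ep f)\zeta$ is a $+$-innovation, and $t+x$ increases along $\Sigma$ at speed one or two. So Lemma \ref{lem:lag} applies to it with $h=2\ep$. The integral of $(f-\tau_+^\ep f)\zeta$ is $O_\prec(|\Sigma|\ep^{1/2}ab)$.
\end{proof}

The last lemma belongs to the classical theory of two-parameter integrals \cite{CW75}.

\begin{lemma}\label{lem:cone}
Let $S$ be bounded and causal. Along every $\pm$-ray, $\Mc[S]$ is a continuous martingale for the filtration $\Gc^\pm_{t\pm x}$, with bracket $\frac12I_\mp(SS^T)\,dt$. Consequently, for fields bounded by a fixed constant,
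\begin{equation}\label{eq:BDG}
\big\|J_\pm(g,S)(z)-J_\pm(\bar g,\bar S)(z)\big\|_p^2\leq Cp\int_0^t\sup_{[0,s]\times\R}\big(\|g-\bar g\|_p^2+\|S-\bar S\|_p^2\big)\,ds.
\end{equation}
\end{lemma}

\begin{proof}
Tile the plane by small squares with null sides, and set $S=0$ for $t<0$. On each square, replace $S$ by its average over the square directly below it. This average is determined by the noise in the backward cone of the common vertex of the two squares. For such step fields, the first claim follows from the independence properties of $\xi$. The step fields converge to $S$ locally in mean square as the mesh tends to zero, so the claim holds for $S$. The estimate \eqref{eq:BDG} then follows from the Burkholder-Davis-Gundy and Minkowski inequalities.
\end{proof}

\section{Stochastic objects}\label{sec:objects}

This section has two main results. The first one controls the frames for all times.

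\begin{proposition}[Control of the frames]\label{prop:apriori}
We have $w_\pm\prec\ep^{-1/2}$, $\Omega_\pm\prec\ep^{-1/2}$, and $\Lambda_\pm\prec1$.
\end{proposition}

The second one converts integrals along rays into It\^o integrals. Let $\hat X_\pm(t,x)=X_\pm(t-\ep,x)$, which is causal. We write $\hat O_\pm$ and $\hat S_\pm$ for the functions $O$ and $S$ evaluated at $(t,\hat X_\pm)$.

\begin{proposition}[Approximate It\^o formula]\label{prop:ito}
For every smooth $f$ and $t\geq0$,
\begin{align*}
I_+\big(f(X_+)w_+\big)={}&J_+\big(f(\hat X_+)\hat O_-,\hat S_-\big)\\
&+I_+\big(f(X_+)O_-K_-+\tfrac14B_f(X_+,X_-):Q_-\big)+O_\prec(\ep^{1/6}).
\end{align*}
\end{proposition}

\subsection{Control of the frames}

A direct estimate of \eqref{eq:Omega} gives only $\Omega_\pm\prec\ep^{-1}$. To gain a factor $\ep^{1/2}$ in $\Omega_-$, we use the oscillation of $w_-$ along the $-$-ray. This requires control of $\Omega_+$, so the two bounds must be proved together.

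\begin{proof}[Proof of Proposition \ref{prop:apriori}]
\emph{Step 1: Polynomial bounds.} By \eqref{eq:Lambda} and \eqref{eq:ansatz},
\begin{equation}\label{eq:w-volterra}
|w_\mp|\leq C\big(1+|N_\pm|+I_\pm|w_\pm|\big).
\end{equation}
We iterate this inequality, which is allowed because $w_\pm$ are continuous. Together with \eqref{eq:N-bounds}, this gives $w_\pm,\Lambda_\pm\prec\ep^{-1/2}$. Then \eqref{eq:Omega} gives $\Omega_\pm\prec\ep^{-1}$, so all first derivatives of $\phi$ and $E_\pm$ are $O_\prec(\ep^{-1})$.

Next we take spatial differences in \eqref{eq:N}--\eqref{eq:ansatz}. We apply the Burkholder-Davis-Gundy inequality to the first of these equations and Gronwall's inequality to the other two. Together with the evident bounds along rays, this shows that each $h\in\{\phi,E_\pm,N_\pm,w_\pm\}$ satisfies
\[
h(z)-h(z')\prec\ep^{-2}|z-z'|^{1/2}\qquad\text{for }|z-z'|\leq1.
\]
Therefore Lemma \ref{lem:grid} applies to all fields obtained from these by smooth operations of polynomial growth, absolute values, shifts, and integrals along rays.

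\emph{Step 2: A good event.} Fix $x_*\in\R$, and set $\mathsf T=\triangle(T,x_*)$ and $\ell=(\log\frac1\ep)^{2/3}$. We claim that, with overwhelming probability,
\begin{align}
\sup_{\mathsf T}\big(|N_\pm|+|w_\pm|\big)&\leq C\ell\ep^{-1/2},\label{eq:good1}\\
\int_\Sigma|N_\mp|&\leq C\ep^{-1/2}\big(|\Sigma|+\ep^{1/4}\big)\quad\text{for all $\pm$-ray segments }\Sigma\subset\mathsf T.\label{eq:good2}
\end{align}
By \eqref{eq:N-bounds}, the probability that $|N_\pm(z)|>\ell\ep^{-1/2}$ is at most $Ce^{-c\ell^2}$, which is $O(\ep^D)$ for every $D$. So \eqref{eq:good1} follows from Lemma \ref{lem:grid} and \eqref{eq:w-volterra}.

For \eqref{eq:good2}, fix $\Sigma$ and subtract from $|N_\mp(t,x)|$ its conditional expectation given $\Gc^\pm_{t\pm x-\ep}$. The conditional expectation is at most $C\ep^{-1/2}$ by \eqref{eq:N-bounds}. The integral of the difference is $O_\prec(1)$ by Lemma \ref{lem:lag}. Lemma \ref{lem:grid} then makes the estimate uniform in $\Sigma$.

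\emph{Step 3: A Volterra inequality.} Up to bounded terms, both $\ep^{1/2}\Omega_-$ and $\Lambda_-$ have the form $I_-(fw_-)$, with
\[
f=\ep^{1/2}E_-^T\Rc(\phi)[\,\cdot\,,w_+]E_-\qquad\text{or}\qquad f=-\gamma O_-^{-1}.
\]
Let $\tau=\tau_-^\ep$. The equations along $-$-rays and Step 1 give $(1-\tau)(\phi,E_-,\Lambda_-)\prec\ep^{1/2}$. By \eqref{eq:ansatz} and \eqref{eq:N-bounds}, we also have $(1-\tau)w_+\prec1$. Hence in both cases
\begin{equation}\label{eq:f}
f\prec1,\qquad(1-\tau)f\prec\ep^{1/2},\qquad\text{and}\qquad\sup_{\mathsf T}|f|\leq C\ell\ \text{ on the event \eqref{eq:good1}}.
\end{equation}
Inserting \eqref{eq:ansatz}, we decompose
\begin{equation}\label{eq:split}
fw_-=\tau(fO_+)N_++(f-\tau f)(\tau O_+)N_++f(O_+-\tau O_+)N_++fO_+\Lambda_+.
\end{equation}
The $I_-$-integral of the first term is $O_\prec(1)$ by Lemma \ref{lem:lag}. The second term is $O_\prec(1)$ pointwise. By Lemma \ref{lem:grid}, for any fixed $\kappa>0$, the integrals of these two terms are bounded on $\mathsf T$ by $C\ep^{-\kappa}$ with overwhelming probability.

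To treat the last two terms, we define the nondecreasing function
\[
\nu(t)=\ell+\max_\pm\,\sup\big\{\ep^{1/2}|\Omega_\pm(t',x')|+|\Lambda_\pm(t',x')|:(t',x')\in\mathsf T,\ t'\leq t\big\}.
\]
By \eqref{eq:Omega} and \eqref{eq:good1}, we have $|O_+-\tau O_+|\leq C\ep^{1/2}\nu(t)$ at time $t$. So the last two terms in \eqref{eq:split} are bounded by $C\ell(1+\ep^{1/2}|N_+|)\nu(t)$. Combining this with the mirror estimates, we find that, with overwhelming probability and for all $t\leq T$,
\begin{equation}\label{eq:volterra}
\nu(t)\leq C\ep^{-\kappa}+C\ell\,\max_\pm\,\sup_\Sigma\int_\Sigma\big(1+\ep^{1/2}|N_\mp|\big)\,\nu(s)\,ds.
\end{equation}
Here $\Sigma$ ranges over the $\pm$-ray segments in $\mathsf T\cap\{s\leq t\}$.

\emph{Step 4: Conclusion.} Divide $[0,T]$ into at most $C\ell$ intervals of length at most $c/\ell$. If $c$ and $\ep$ are small, then \eqref{eq:good2} shows that $C\ell\int(1+\ep^{1/2}|N_\mp|)\,ds\leq\frac12$ over each of these intervals, on every ray. Let $\nu_k<\infty$ be the value of $\nu$ at the end of the $k$-th interval. Then \eqref{eq:volterra} gives
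\[
\nu_k\leq C\ep^{-\kappa}+\tfrac12\sum_{j=1}^k\nu_j,\qquad\text{and hence}\qquad\nu_k\leq2^kC\ep^{-\kappa}.
\]
Since $\ell=o(\log\frac1\ep)$, we conclude that $\nu(T)\leq\ep^{-2\kappa}$ with overwhelming probability. On the exceptional event, we use H\"older's inequality and the polynomial bounds of Step 1. As $\kappa$ and $x_*$ were arbitrary, the proof is complete.
\end{proof}

\begin{remark}
If we used \eqref{eq:good1} in place of \eqref{eq:good2} in Step 4, the loss would be $e^{C\ell^2T}$. Even with the smallest possible choice of $\ell$, this is a power $\ep^{-CT}$. The averaged bound \eqref{eq:good2} is what makes the argument global in time.
\end{remark}

\subsection{Increments}

\begin{corollary}\label{cor:increments}
The following estimates and their mirror images hold, as long as all points involved have times in $[-\frac12,T]$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item All first derivatives of $X_+$ and $X_-$ are $O_\prec(\ep^{-1/2})$.
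\item If $f$ is $\ep$-causal, $f\prec1$, and $(1-\tau_-^\ep)f\prec\ep^{1/2}$, then $\int_\Sigma fw_-\prec|\Sigma|^{1/2}$ for every segment $\Sigma$ of a $-$-ray. In particular, $I_-\Theta_-\prec1$ and $L_-\prec1$.
\item $(1-\tau_-^r)(\phi,E_-,\Lambda_-)\prec r^{1/2}$ and $(1-\tau_-^r)(N_-,w_+,\Omega_-)\prec(r/\ep)^{1/2}$.
\item $(1-\tau_+^d)(1-\tau_-^r)(\phi,E_-)\prec d\,(r/\ep)^{1/2}$.
\end{enumerate}
\end{corollary}

\begin{proof}
For $\phi$ and $E_\pm$, part (a) follows from \eqref{eq:frames}, \eqref{eq:Omega}, and Proposition \ref{prop:apriori}. For $Q_\pm$, we use that $\partial_\pm Q_\pm$ is bounded and that $\partial_xQ_\pm=I_\pm(1_{t\geq0}\partial_x(S_\pm S_\pm^T))$.

For (b), write $fw_-=fO_+N_++fO_+\Lambda_+$. The second term is $O_\prec(1)$. By (a), Lemma \ref{lem:innovation} applies to the first term.

For (c), we apply (b) to the equations for $\phi$, $E_-$, $\Lambda_-$, and $\ep^{1/2}\Omega_-$, using \eqref{eq:f} for the last two. The bounds for $N_-$ and $w_+$ then follow from \eqref{eq:N-bounds} and \eqref{eq:ansatz}.

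Finally, (c) and \eqref{eq:Omega} give $(1-\tau_-^r)\partial_+(\phi,E_-)\prec(r/\ep)^{1/2}$. Integrating along a $+$-ray yields (d).
\end{proof}

The next lemma moves the coefficient in the formula for $\Omega_-$ to a neighboring ray. There it can be treated as known when we take conditional expectations.

\begin{lemma}\label{lem:freeze}
Uniformly in $0\leq d\leq2\ep$ and $t\geq0$, we have
\[
\Omega_-=I_-\big((\tau_+^d\Theta_-)(N_-,\cdot\,)\big)+O_\prec(1).
\]
\end{lemma}

\begin{proof}
By Corollary \ref{cor:increments}(b) and (c), we have $I_-(\Theta_-(\Lambda_-,\cdot))\prec1$. Thus \eqref{eq:Omega} gives the claim for $d=0$. In general, let $\tau=\tau_+^d$ and $\delta=1-\tau$. By \eqref{eq:ansatz}, we can write $\Theta_-(u,\cdot)=\vartheta[N_++\Lambda_+,u]$, where the bilinear map $\vartheta$ is a smooth function of $(t,\phi,E_+,E_-)$. Corollary \ref{cor:increments}(a) and (d), their mirror images, and Taylor's formula give
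\[
\delta\vartheta\prec\ep^{1/2},\qquad(1-\tau_-^\ep)\tau\vartheta\prec\ep^{1/2},\qquad(1-\tau_-^\ep)\delta\vartheta\prec\ep.
\]
We must bound the $I_-$-integral of
\[
(\delta\Theta_-)(N_-,\cdot)=(\delta\vartheta)[N_+,N_-]+(\tau\vartheta)[\delta N_+,N_-]+(\delta\vartheta)[\Lambda_+,N_-]+(\tau\vartheta)[\delta\Lambda_+,N_-].
\]
The last two terms are $O_\prec(1)$ pointwise, because $\delta\Lambda_+\prec\ep^{1/2}$. To the first two terms we apply the mirror image of Lemma \ref{lem:innovation}, recalling that $(1-\tau_-^\ep)N_-\prec1$. For the first term, we take $\zeta=N_+$ and $f=(\delta\vartheta)[\cdot,N_-]$, with $a=1$ and $b=\ep^{-1/2}$. For the second term, we take $\zeta=\delta N_+$ and $f=(\tau\vartheta)[\cdot,N_-]$, with $a=\ep^{-1/2}$ and $b=1$. Both integrals are $O_\prec(1)$.
\end{proof}

\subsection{The resonant part}

In the rest of this section, we fix a smooth $f$ and write $g=f(X_+)O_-$ and $B=B_f(X_+,X_-)$.

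\begin{lemma}\label{lem:resonant}
We have $I_+\big((g-\tau_+^\ep g)N_-\big)=\frac14I_+(B:Q_-+gL_-)+O_\prec(\ep^{1/2})$.
\end{lemma}

\begin{proof}
In this proof, we drop the subscript $-$ from $N$, $S$, $Q$, $L$, $\Theta$, and $\Omega$. Fix the $+$-ray $z(s)=(s,x_0+s)$. For a field $h$, let $h_r(t')=h(t',x_0+2r-t')$ be its restriction to the $-$-ray through $z(r)$, and let $h(r)=h_r(r)$.

The integrands on both sides are $O_\prec(1)$, so we may discard the range $s\leq2\ep$. For $s\geq2\ep$, we set
\[
s_*=s-2\ep,\qquad\Gc_s=\Gc^+_{x_0+2s-3\ep}.
\]
If $h$ is $\ep$-causal, then the whole function $h_{s_*}$ is $\Gc_s$-measurable. On the other hand, for $r\in[s-\ep,s]$, the integrand of $N_r$ vanishes on the half-plane that generates $\Gc_s$.

\emph{Step 1: The tensor product.} Let $c_\ep(u)=\int\rho_\ep(y)\rho_\ep(y+u)\,dy$. This function is even, is supported in $[-2\ep,2\ep]$, has integral one, and is bounded in $L^1$ uniformly in $\ep$. Hence
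\begin{equation}\label{eq:quarter}
\int_{s-\ep}^sc_\ep(2(s-r))\,dr=\frac14.
\end{equation}
For $r\in[s-\ep,s]$ and $0\leq t'\leq r$, the conditional It\^o isometry of Lemma \ref{lem:enlarge} gives
\begin{equation}\label{eq:tensor}
\E\big[N_r(t')\otimes N(s)\mid\Gc_s\big]=c_\ep(2(s-r))\Big(Q_{s_*}(t')+\int_0^{t'}e(t'')\,dt''\Big).
\end{equation}
Here $e=\E[S_rS_s^T\mid\Gc_s]-S_{s_*}S_{s_*}^T$, and $e\prec\ep^{1/2}$ by Corollary \ref{cor:increments}(a).

\emph{Step 2: Expansion of the increment.} By \eqref{eq:frames}, we have $\partial_+f(X_+)=f'[w_+]+O(1)$. Using \eqref{eq:ansatz}, \eqref{eq:Omega}, \eqref{eq:B}, and $\Lambda_-\prec1$, we obtain
\[
\partial_+g=B(N,\cdot\,)+g\,\Omega+O_\prec(1).
\]
We integrate this identity over $r\in[s-\ep,s]$ and apply it to $N(s)$. We then replace $B(r)$ and $g(r)$ by their values at $s_*$, using Corollary \ref{cor:increments}(a). We also replace $\Omega(r)$ using Lemma \ref{lem:freeze}, with $d=r-s_*\in[\ep,2\ep]$. Each replacement costs $O_\prec(\ep^{1/2})$. The result is
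\[
\big(g(s)-g(s-\ep)\big)N(s)=y_s+O_\prec(\ep^{1/2}),
\]
where
\[
y_s=\int_{s-\ep}^s\Big(B(s_*)\big(N(r),N(s)\big)+g(s_*)\int_0^r\Theta_{s_*}(t'-d)\big(N_r(t'),N(s)\big)\,dt'\Big)dr.
\]
This identity shows that $y_s\prec1$. Since $y_s$ is $\Gc_{s+2\ep}$-measurable, Lemma \ref{lem:lag} gives
\[
\int_{2\ep}^t\big(y_s-\E[y_s\mid\Gc_s]\big)\,ds\prec\ep^{1/2}.
\]

\emph{Step 3: Contraction.} The coefficients $B(s_*)$, $g(s_*)$, and $\Theta_{s_*}$ are $\Gc_s$-measurable. So both terms of $\E[y_s\mid\Gc_s]$ are contractions of the tensor \eqref{eq:tensor}. By \eqref{eq:quarter}, the first term contributes $\frac14(B:Q)(s_*)+O_\prec(\ep^{1/2})$.

For the second term, we substitute $u=t'-d$, which ranges over $[-d,s_*]$. Since $\Theta$ is bounded for negative times, the range $u<0$ contributes $O(\ep)$. It remains to evaluate
\[
\int_0^{s_*}\Theta_{s_*}(u):\big(Q_{s_*}(u)+\tilde e(u)\big)\,du,\qquad\tilde e(u)=Q_{s_*}(u+d)-Q_{s_*}(u)+\int_0^{u+d}e.
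\]
The term with $Q_{s_*}$ equals $L(s_*)$. The term with $\tilde e$ cannot be bounded pointwise, because $\Theta$ has size $\ep^{-1/2}$. However, $\tilde e(0)\prec\ep$, and
\[
\tilde e\,'(u)=(SS^T)_{s_*}(u+d)-(SS^T)_{s_*}(u)+e(u+d)\prec\ep^{1/2}.
\]
Since $I_-\Theta\prec1$, an integration by parts shows that this term is $O_\prec(\ep^{1/2})$. Using \eqref{eq:quarter} again, we arrive at
\[
\E[y_s\mid\Gc_s]=\tfrac14(B:Q+gL)(s-2\ep)+O_\prec(\ep^{1/2}).
\]
We integrate in $s$. The shift by $2\ep$ changes the integral by $O_\prec(\ep)$, because $L\prec1$.
\end{proof}

\subsection{The martingale part}

\begin{lemma}\label{lem:martingale}
With $\hat g=f(\hat X_+)\hat O_-$, we have $I_+\big((\tau_+^\ep g)N_-\big)=J_+(\hat g,\hat S_-)+O_\prec(\ep^{1/6})$.
\end{lemma}

\begin{proof}
Let $z(s)=(s,x_0+s)$ and $\delta=\ep^{2/3}$. We partition $[0,t]$ by the points $s_k=\min(k\delta,t)$. The variable $g_k=g(z(s_k-\ep))$ is $\Gc^+_{x_0+2s_k-\ep}$-measurable. On $[s_k,s_{k+1}]$, both $\tau_+^\ep g$ and $\hat g$ differ from $g_k$ by $O_\prec(\delta\ep^{-1/2})$, by Corollary \ref{cor:increments}(a). By Lemmas \ref{lem:lag} and \ref{lem:cone}, replacing them by $g_k$ changes the two integrals by $O_\prec(\delta\ep^{-1/2})=O_\prec(\ep^{1/6})$. It remains to bound $\sum_kg_kD_k$, where
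\[
D_k=\int_{s_k}^{s_{k+1}}N_-(z(s))\,ds-\Mc[\hat S_-](z(s_{k+1}))+\Mc[\hat S_-](z(s_k)).
\]
Let $\Pi_k=\triangle(z(s_{k+1}))\setminus\triangle(z(s_k))$. By the stochastic Fubini theorem, $D_k=\frac12\int H_k\,d\xi$, with
\[
H_k(t',y)=\int_\R(1_{\Pi_k}S_-)(t',x')\,\rho_\ep(x'-y)\,dx'-(1_{\Pi_k}\hat S_-)(t',y).
\]
Each time slice of $\Pi_k$ is an interval of length at most $2\delta$. Within distance $\ep$ of its endpoints, $H_k$ is bounded. In the rest of the interval it is $O_\prec(\ep^{1/2})$, and elsewhere it vanishes. Thus $D_k\prec\ep^{1/2}$.

By Lemma \ref{lem:enlarge}, $D_k$ is centered conditionally on $\Gc^+_{x_0+2s_k-\ep}$. It is also $\Gc^+_{x_0+2s_{k+1}+\ep}$-measurable. Hence the terms $g_kD_k$ with $k$ of a fixed parity are martingale differences. Burkholder's inequality gives $\sum_kg_kD_k\prec(\ep/\delta)^{1/2}=\ep^{1/6}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:ito}}
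By \eqref{eq:ansatz},
\[
f(X_+)w_+=(\tau_+^\ep g)N_-+(g-\tau_+^\ep g)N_-+g\Lambda_-.
\]
We apply Lemma \ref{lem:martingale} to the first term and Lemma \ref{lem:resonant} to the second. Since $K_-=\Lambda_-+\frac14L_-$, this gives the claim.\qed

\section{Nonlinear estimates}\label{sec:nonlinear}

We now show that the It\^o system is stable. Fix $T$ and $p$, and let $\eta\geq0$. Let $Y_\pm=(X_\pm,K_\pm)$ be measurable fields on $[0,T]\times\R$ such that $X_\pm$ takes values in a fixed compact set and $\|K_\pm\|_p$ is bounded. We call $Y$ an \emph{$\eta$-solution} if there are continuous causal fields $\hat X_\pm$, with values in the same compact set, such that
\begin{equation}\label{eq:approx-system}
Y_\pm=Y_\pm^0+J_\pm\big(\sF(\hat X_\pm)\hat O_\mp,\hat S_\mp\Uc\big)+I_\pm\big(\sF(X_\pm)O_\mp K_\mp+\sH(X_\pm,X_\mp)\big)+\mathsf r_\pm
\end{equation}
and $\|\mathsf r_\pm\|_p+\|X_\pm-\hat X_\pm\|_p\leq\eta$ at every point. Stochastic integrals are taken in jointly measurable versions.

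\begin{proposition}[Stability]\label{prop:stability}
Let $Y$ and $\bar Y$ be $\eta$-solutions with the same $Y^0$ and $\Uc$. Then, for every $\ell\geq1$,
\[
\sup_{[0,T]\times\R}\|Y_\pm-\bar Y_\pm\|_p\leq Ce^{C\ell}\big(\eta+e^{-c\ell^2}\big),
\]
where $C$ and $c$ do not depend on $\eta$ or $\ell$. In particular, the It\^o system has at most one solution.
\end{proposition}

The coefficients of \eqref{eq:system} are Lipschitz except for the unbounded factor $K_\mp$. We compensate for this by its Gaussian tails, in the spirit of Yudovich's uniqueness argument \cite{Y63}.

\begin{proof}
\emph{Step 1: Tails of $K$.} The last component of \eqref{eq:approx-system} has the form
\[
K_\pm=a_\pm+I_\pm(b_\pm K_\mp)+\mathsf r^K_\pm.
\]
Here $b_\pm$ is bounded, and $\|a_\pm\|_{p'}\leq C\sqrt{p'}$ for all $p'\geq2$ by \eqref{eq:BDG}. We solve this linear Volterra equation by its Neumann series, separately for the sources $a$ and $\mathsf r^K$. This gives $K=K'+K''$, with $\|K'\|_{p'}\leq C\sqrt{p'}$ for all $p'$ and $\|K''\|_p\leq C\eta$. Since $X$ and $\bar X$ are bounded, we may split according to whether $|K'|\leq\ell$ and obtain
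\begin{equation}\label{eq:tail}
\big\||K|\,|X-\bar X|\big\|_p\leq\ell\,\|X-\bar X\|_p+C\big(\eta+e^{-c\ell^2}\big).
\end{equation}

\emph{Step 2: Gronwall's argument.} Let $D(t)=\max_\pm\sup_{[0,t]\times\R}\|Y_\pm-\bar Y_\pm\|_p$, which is finite. We subtract the two equations \eqref{eq:approx-system}. We estimate the martingale terms by \eqref{eq:BDG} and the drift terms by \eqref{eq:tail}. This yields
\[
D(t)\leq C\big(\eta+e^{-c\ell^2}\big)+C\Big(\int_0^tD(s)^2\,ds\Big)^{1/2}+C\ell\int_0^tD(s)\,ds.
\]
For $\lambda>0$, the quantity $D_\lambda=\sup_{t\leq T}e^{-\lambda t}D(t)$ therefore satisfies
\[
D_\lambda\leq C\big(\eta+e^{-c\ell^2}\big)+C\big(\lambda^{-1/2}+\ell\lambda^{-1}\big)D_\lambda.
\]
Choosing $\lambda$ as a large multiple of $\ell$ proves the estimate. For uniqueness, take $\eta=0$ and let $\ell\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We restore the superscript $\ep$.

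\emph{Step 1: Pointwise convergence.} We integrate \eqref{eq:ODE} and apply Proposition \ref{prop:ito} and its mirror image with $f=\sF$. By Corollary \ref{cor:increments}(a), we also have $X^\ep-\hat X^\ep\prec\ep^{1/2}$. Thus, for all $p$ and $\kappa>0$, the field $Y^\ep$ is an $\eta$-solution with $\Uc=\Id$ and $\eta=C\ep^{1/6-\kappa}$. Proposition \ref{prop:stability} with $\ell=(\log\frac1\ep)^{2/3}$ now gives
\begin{equation}\label{eq:cauchy}
Y^\ep-Y^{\bar\ep}\prec\ep^{1/6}\qquad\text{for all }\bar\ep\leq\ep.
\end{equation}
This remains true if the two fields are built from different mollifiers. Hence $Y^\ep$ converges in $L^p$, uniformly on $[0,T]\times\R$, to a measurable limit $Y=(X,K)$ that does not depend on $\rho$.

By \eqref{eq:cauchy} and Corollary \ref{cor:increments}(a), the increment of $X^\ep-X^{\ep/2}$ between two points $z$ and $z'$ is
\[
O_\prec\big(\min(\ep^{1/6},\ep^{-1/2}|z-z'|)\big)=O_\prec\big(\ep^{1/12}|z-z'|^{1/8}\big).
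\]
Kolmogorov's criterion and summation over dyadic $\ep$ show that $X$ has a continuous version. It is causal, being the limit of $\hat X^\ep$. By \eqref{eq:BDG} and H\"older's inequality, we may pass to the limit in \eqref{eq:approx-system}. So $Y$ solves the It\^o system, and it is the only solution by Proposition \ref{prop:stability}.

\emph{Step 2: Convergence of the position.} Any two points of $\mathcal D$ are joined by two ray segments of comparable total length, after enlarging $T$. Corollary \ref{cor:increments}(c) therefore gives $\phi^\ep(z)-\phi^\ep(z')\prec|z-z'|^{1/2}$. Let $\bar\ep\in[\ep/2,\ep]$ and $\alpha<\alpha'<\frac12$. By \eqref{eq:cauchy}, the increment of $\phi^\ep-\phi^{\bar\ep}$ is
\[
O_\prec\big(\min(\ep^{1/6},|z-z'|^{1/2})\big)=O_\prec\big(\ep^{(1-2\alpha')/6}|z-z'|^{\alpha'}\big).
\]
Kolmogorov's criterion yields $\|\phi^\ep-\phi^{\bar\ep}\|_{C^\alpha(\mathcal D)}\prec\ep^{(1-2\alpha')/6}$. Summing over dyadic scales gives the stated bound for $\phi^\ep-\phi$.

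\emph{Step 3: Convergence of the velocity.} Let $V^\ep(t,x)=\int_0^x\partial_t\phi^\ep(t,y)\,dy$. We claim that, on bounded sets,
\begin{equation}\label{eq:V}
V^\ep(z)-V^\ep(z')\prec|z-z'|^{1/2}.
\end{equation}
Since $2\partial_t\phi^\ep=w_++w_-$, it suffices by symmetry to treat $w_+$. Let $\Sigma$ be a horizontal segment at time $t\geq0$. By \eqref{eq:ansatz} and Lemma \ref{lem:innovation}, we have $\int_\Sigma w_+\prec|\Sigma|^{1/2}$. This controls the spatial increments.

For the increments in time, let $\tau=\tau_-^r$ with $r\leq t$. By Corollary \ref{cor:increments}(c),
\[
w_+-\tau w_+=(O_--\tau O_-)N_-+(\tau O_-)(N_--\tau N_-)+O_\prec(r^{1/2}).
\]
By Corollary \ref{cor:increments}(c) and (d), Lemma \ref{lem:innovation} applies to the first term with $a=r^{1/2}$ and $b=\ep^{-1/2}$. It applies to the second term with $a=1$ and $b=(r/\ep)^{1/2}$. Hence $\int_\Sigma(w_+-\tau w_+)\prec r^{1/2}$. The shift $\tau$ also moves the endpoints of $\Sigma$ by $r$, which costs $O_\prec(r^{1/2})$ by the spatial estimate. This proves \eqref{eq:V}.

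Now let $\bar\ep\in[\ep/2,\ep]$. The average of $V^\ep-V^{\bar\ep}$ over a time interval $[t,t+r]$ is a spatial integral of a difference quotient of $\phi^\ep-\phi^{\bar\ep}$. It is therefore $O_\prec(\ep^{1/6}/r)$. Using \eqref{eq:V} and choosing $r=\ep^{1/9}$, we obtain $V^\ep-V^{\bar\ep}\prec\ep^{1/18}$. As in Step 2, it follows that $V^\ep$ converges in $C^\alpha(\mathcal D)$ at a polynomial rate. The spatial derivative of the limit equals $\partial_t\phi$ in the sense of distributions, which completes the proof.
\end{proof}

\section{Gauge-covariance}\label{sec:gauge}

At the level of \eqref{eq:SWMe}, rotating the noise does not commute with mollifying it. The It\^o system no longer contains a mollifier, so we can deduce the covariance from uniqueness.

\begin{proof}[Proof of Theorem \ref{thm:gauge}]
Let $\bar Y$ be the solution of the It\^o system for $(\bar\sigma,\xi)$, and set $\Uc=U(\bar\phi)$. This is a causal $O(m)$-valued field. By L\'evy's characterization, $\bar\xi=\Uc\xi$ is a space-time white noise.

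The coefficient $\sF$ does not involve $\sigma$, and $\sH$ involves it only through $\sigma\sigma^T=\bar\sigma\bar\sigma^T$. Moreover, $\bar\sigma(\bar\phi)=\sigma(\bar\phi)\Uc$. Hence $\bar Y$ solves \eqref{eq:system} with coefficient $\sigma$, noise $\xi$, and this field $\Uc$.

Now let $Y$ be the solution of the It\^o system for $(\sigma,\bar\xi)$. Since $\Uc$ is causal, the restriction of $\bar\xi$ to $\triangle(z)$ is determined by the restriction of $\xi$ to $\triangle(z)$. So the fields $X_\pm$ of $Y$ are also causal with respect to $\xi$. Associativity of the stochastic integral gives
\[
\int_{\triangle(z)}S_\pm\,d\bar\xi=\int_{\triangle(z)}S_\pm\Uc\,d\xi.
\]
The integrals $J_\pm$ have continuous integrands. They are therefore limits in probability of left-point Riemann sums, and they are the same in the filtrations of $\bar\xi$ and of $\xi$. Thus $Y$ also solves \eqref{eq:system} with coefficient $\sigma$, noise $\xi$, and the field $\Uc$. Proposition \ref{prop:stability} gives $Y=\bar Y$, which is the claimed identity.

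Finally, suppose only that $\sigma\sigma^T=\bar\sigma\bar\sigma^T$. After adding zero columns, we may assume that both coefficients act on the same space $\R^m$. The set of pairs $(q,U)\in M\times O(m)$ with $\sigma(q)U=\bar\sigma(q)$ is compact and has a nonempty fiber over every $q$. It therefore has a Borel section. Since $\bar\xi$ and $\xi$ have the same law, so do $\Phi(\bar\sigma,\xi)$ and $\Phi(\sigma,\xi)$.
\end{proof}

\appendix

\section{Reduction to a grid}

\begin{lemma}\label{lem:grid}
Let $(y_\lambda)$ be a continuous real random field, depending on $\ep$, indexed by a fixed bounded convex body in $\R^k$. Suppose that $y_\lambda-y_{\lambda'}\prec\ep^{-C_0}|\lambda-\lambda'|^{1/2}$ for some $C_0$. If $y_\lambda\leq0$ with overwhelming probability, uniformly in $\lambda$, then $\sup_\lambda y_\lambda\leq1$ with overwhelming probability.
\end{lemma}

\begin{proof}
By Kolmogorov's criterion, the $C^{1/4}$-seminorm of $y$ is $O_\prec(\ep^{-C_0})$. Hence it is at most $\ep^{-C_0-1}$ with overwhelming probability. Choose a net of mesh $\ep^{4C_0+4}$ with polynomially many points. By a union bound, $y\leq0$ on this net with overwhelming probability. On the intersection of the two events, $y\leq1$ everywhere.
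\end{proof}

\end{document}
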